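\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sinc}{\operatorname{sinc}}

\begin{document}
\title{On Conformal Field Theories with Large Scalar Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the dimension of the lightest scalar in a unitary, modular invariant two-dimensional conformal field theory, and prove two numerical predictions of Collier, Lin, Wang and Yin. Every theory of central charge $0<c\leq 8$ has a relevant scalar, with the single exception of the $E_8$ model at level one. For $1<c<25$ there is a non-vacuum scalar Virasoro primary of dimension at most $C(25-c)^{-2}$, where $C$ is an absolute constant. We also deduce the sharp bound for the shortest isotropic vector of a Narain lattice of signature $(8,8)$.
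\end{abstract}

\section{Introduction}

A {\bf partition function} of central charge $c>0$ is a series
\begin{equation}
Z(\tau,\tau')=\sum_{h,h'} d(h,h')\,q^{\,h-c/24}\,q'^{\,h'-c/24},
\qquad q=e^{2\pi i\tau},\quad q'=e^{2\pi i\tau'},
\end{equation}
which converges absolutely for $\tau,\tau'$ in the upper half-plane $\HH$ and has two properties.
\begin{itemize}
\item[(P1)] The coefficients are non-negative real numbers, supported on a locally finite set of pairs with $h,h'\geq 0$ and $h-h'\in\Z$, and $d(0,0)=1$.
\item[(P2)] $Z(-1/\tau,-1/\tau')=Z(\tau,\tau')$.
\end{itemize}
A pair with $d(h,h')>0$ is called a {\bf state} of {\bf dimension} $\Delta=h+h'$, and $(0,0)$ is the {\bf vacuum}. A state is a {\bf scalar} if $h=h'$. A scalar is {\bf relevant} if $0<\Delta<2$.

For $c>1$, put $\xi=(c-1)/24$ and let $\eta$ be the Dedekind function. We say that $Z$ is of {\bf Virasoro type} if
\begin{equation}\label{vir}
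\eta(\tau)\eta(\tau')Z(\tau,\tau')=\sum_{h,h'}n(h,h')\chi_h(\tau)\chi_{h'}(\tau'),\qquad n(h,h')\geq0,
\end{equation}
where $\chi_0=q^{-\xi}(1-q)$ and $\chi_h=q^{h-\xi}$ for $h>0$. The pairs with $n(h,h')>0$ are the {\bf primaries}. The torus partition function of a compact, unitary, bosonic conformal field theory with both central charges equal to $c$ has these properties, with $\tau'=-\bar\tau$.

The modular bootstrap asks what (P1) and (P2) imply about the spectrum. Hellerman \cite{hel} and Friedan and Keller \cite{fk} bounded the dimension of the lightest primary of unspecified spin. Hartman, Maz\'a\v{c} and Rastelli \cite{hmr} obtained the bound $c/8+1/2$ for $1<c\leq4$. A state of dimension less than one is a scalar, so their result gives a relevant scalar for $1<c<4$. Beyond that range, such bounds may be met by a state of spin one and do not locate the scalars.

Collier, Lin, Wang and Yin \cite{clwy} investigated the scalars by semidefinite programming, with the spin and the derivative order truncated. Their extrapolations show two thresholds. The first is $c=8$. Below it they find a relevant scalar, and at $c=8$ their bound has a kink at $\Delta=2$, which they expected to be exact. This value is attained by the $E_8$ model at level one, whose partition function is
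\[
Z_{E_8}(\tau,\tau')=\frac{E_4(\tau)E_4(\tau')}{\eta(\tau)^8\eta(\tau')^8}.
\]
The second threshold is $c=25$, up to which the scalar gap appears to be bounded. To our knowledge neither prediction has been proved. We establish both.

\begin{theorem}\label{A}
Let $Z$ be a partition function of central charge $c$.
\begin{itemize}
\item[(a)] If $0<c<8$, then $Z$ has a scalar whose dimension satisfies
\[
\frac{c}{12}<\Delta<\frac{c+16}{12}.
\]
In particular, $Z$ has a relevant scalar.
\item[(b)] If $c=8$ and $Z$ has no relevant scalar, then $Z=Z_{E_8}$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{B}
There is an absolute constant $C$ such that every partition function of Virasoro type with $1<c<25$ has a scalar primary with
\[
0<\Delta\leq \frac{C}{(25-c)^2}.
\]
\end{theorem}

\noindent Conserved currents are allowed in both statements, and the multiplicities need not be integers. Part (b) is sharp. We do not claim that the bound in (a) or the exponent in Theorem \ref{B} is optimal. In particular, we do not prove the formula $c/6+1/3$ for the optimal gap on $1\leq c\leq4$, which was also observed in \cite{clwy}. For $c\geq25$, that paper exhibits a non-compact modular invariant spectrum with no scalar primaries at all.

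The proofs use several earlier ideas. For Theorem \ref{A} we multiply two contour integral functionals of the kind introduced by Viazovska \cite{via} and Maz\'a\v{c} \cite{maz}; see also \cite{hmr,fgh}. Products of an even and an odd functional are due to Paulos \cite{pau}, and were applied to gap problems by Ghosh and Zheng \cite{gz}. Those papers treat four-point functions, and their functionals are adapted to the energy correlator of the Ising model. Written in the modular function $\lambda$, this correlator differs from $Z_{E_8}$ by an elementary factor, so the shape of our functional is not new. Our contribution is to prove its sign on every state, for the whole range $0<c\leq8$, and to settle the case of equality. For Theorem \ref{B} we use a function which vanishes at non-zero integral spin and has positive Fourier transform. Afkhami-Jeddi, Cohn, Hartman and Tajdini \cite{acht} used a compactly supported function of this type at $c=1$. For $c>1$ the spectrum grows exponentially, and we construct one which is analytic in a strip.

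The physical interest of Theorem \ref{A} comes from the stability of critical points. A relevant scalar is a Lorentz invariant perturbation which grows under the renormalization group. A theory without one is called a dead-end theory \cite{nak}; the perfect metals of \cite{pmn} satisfy a stronger condition of the same kind. Theorem \ref{A} says that the least central charge of a non-trivial, non-chiral, bosonic dead-end theory in two dimensions is exactly eight.

Sections \ref{prelim} and \ref{review} recall the modular forms and contour integrals that we need. Section \ref{sumrule} states a sum rule and derives Theorem \ref{A} from it, and section \ref{proof} proves the sum rule. Theorem \ref{B} is proved in section \ref{25}. Section \ref{narain} contains an application to Narain lattices.

\section{Preliminaries}\label{prelim}

We begin with the standard growth estimate.

\begin{lem}\label{growth}
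For every partition function $Z$ there is a constant $C_Z$ such that, for all $t,t'>0$,
\[
Z(it,it')\leq C_Z\exp\Big(\frac{\pi c}{12}\big(t+t^{-1}+t'+t'^{-1}\big)\Big).
\]
\end{lem}
\begin{proof}
Write $Z(it,it')=e^{\pi c(t+t')/12}N(t,t')$. The function $N$ is non-increasing in each variable. For $t,t'\leq1$, property (P2) gives
\[
N(t,t')\leq Z(i/t,i/t')\leq N(1,1)\,e^{\pi c(1/t+1/t')/12}.
\]
In general, apply this to $\min(t,1)$ and $\min(t',1)$.
\end{proof}

Let $E_2,E_4,E_6$ be the Eisenstein series with constant term one. Let $\theta_2,\theta_3,\theta_4$ be the Jacobi theta constants, with $\theta_3=\sum_{n\in\Z}q^{n^2/2}$, and put $\lambda=\theta_2^4/\theta_3^4$. We use the classical transformation laws
\begin{equation}\label{laws}
\begin{aligned}
\lambda(\tau+1)&=\frac{\lambda}{\lambda-1}, & \theta_3^4(\tau+1)&=\theta_4^4=(1-\lambda)\theta_3^4,\\
\lambda(-1/\tau)&=1-\lambda, & \theta_3^4(-1/\tau)&=-\tau^2\theta_3^4,\\
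\eta(-1/\tau)&=\sqrt{-i\tau}\,\eta, & E_2(-1/\tau)&=\tau^2E_2+\frac{6\tau}{\pi i},
\end{aligned}
\end{equation}
and the identities
\begin{equation}\label{ids}
\begin{aligned}
16\eta^{12}&=\theta_3^{12}\lambda(1-\lambda), &
\frac{d\lambda}{d\tau}&=\pi i\,\theta_3^4\lambda(1-\lambda),\\
\frac{\lambda^2}{1-\lambda}&=256q\prod_{n\geq1}(1+q^n)^{24}, &
\lambda&=16q^{1/2}\prod_{n\geq1}\Big(\frac{1+q^n}{1+q^{n-1/2}}\Big)^8.
\end{aligned}
\end{equation}
We also need
\[
Y=5E_4^2+2E_2E_6-7E_2^2E_4,
\]
a multiple of the extremal quasimodular form of weight eight and depth two of Kaneko and Koike \cite{kk}. With $D=q\,d/dq$, Ramanujan's differential equations give
\begin{align}
Y&=-24DE_6-\tfrac{252}{5}D^2E_4=12096\sum_{n\geq2}n\big(\sigma_5(n)-n\sigma_3(n)\big)q^n,\label{Y}\\
\tfrac16(7E_2E_4-E_6)&=E_6+\tfrac72DE_4=1+\sum_{n\geq1}\big(840n\sigma_3(n)-504\sigma_5(n)\big)q^n.\label{Y1}
\end{align}
The coefficients in \eqref{Y} are positive, since $n\sigma_3(n)<\zeta(3)n^4<n^5$ for $n\geq2$.

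\section{Review of the Contour Integral Functionals}\label{review}

The construction in this section is that of \cite{via}, with an extra factor $\eta^8$. Let $S\tau=-1/\tau$ and $T\tau=\tau+1$. The modular group acts on the right in weight $-2$, so that $(K|S)(\tau)=\tau^2K(-1/\tau)$ and $(K|T)(\tau)=K(\tau+1)$.

\begin{dfn}
A {\bf kernel of sign} $\varepsilon=\pm1$ is a holomorphic function $K$ on $\HH$ such that
\begin{equation}\label{kernel}
K|ST=\varepsilon K|S,\qquad K|T+K|T^{-1}-2K=2\varepsilon K|S,
\end{equation}
and such that $K=O(|\tau|^2|q|^{-1})$ and $K|S=O(|q|^{1/2})$ as $\im\tau\to\infty$ in any vertical strip.
\end{dfn}

\noindent For such a kernel and a holomorphic function $F$, set
\begin{align*}
\Lambda_K(F)={}&\int_{-1}^{i}F\eta^8\,(K|T)\,d\tau+\int_{1}^{i}F\eta^8\,(K|T^{-1})\,d\tau\\
&-2\int_0^iF\eta^8K\,d\tau+2\varepsilon\int_i^{i\infty}F\eta^8\,(K|S)\,d\tau .
\end{align*}
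The first two paths lie on the unit circle and the other two on the imaginary axis. The integrals converge absolutely whenever
\begin{equation}\label{class}
F(\tau)=O\big(e^{2\pi(y+1/y)/3}\big),\qquad y=\im\tau.
\end{equation}
Indeed, $\eta^8\,(K|S)=O(|q|^{5/6})$ at $i\infty$. At a cusp $m\in\{0,\pm1\}$, the form multiplying $F$ is a constant times the pull-back of $\eta^8\,(K|S)\,d\tau$ under $w=-1/(\tau-m)$. The path becomes a vertical ray in $w$, on which $\im w=1/y+O(1)$. Convergence follows from $5/6>1/3$.

\begin{prop}\label{functional}
Let $K$ be a kernel of sign $\varepsilon$.
\begin{itemize}
\item[(a)] If $F$ satisfies \eqref{class} on the four paths, then $\Lambda_K(F\circ S)=\varepsilon\Lambda_K(F)$.
\item[(b)] The function $g_K(x)=\frac i4\Lambda_K(q^{x-1/3})$ is holomorphic for $\re x>-1/2$. For $x>1$,
\[
g_K(x)=\sin^2(\pi x)\int_0^\infty(\eta^8K)(it)\,e^{-2\pi(x-1/3)t}\,dt.
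\]
\end{itemize}
\end{prop}
\begin{proof}
The map $S$ pulls a form $\eta^8L\,d\tau$ back to $\eta^8\,(L|S)\,d\tau$. The relation $STS=T^{-1}ST^{-1}$ and \eqref{kernel} give $K|TS=\varepsilon K|T^{-1}$. Hence the substitution $\tau\mapsto S\tau$ exchanges the first two terms of $\Lambda_K$, and also the last two, each time with a factor $\varepsilon$. This proves (a).

Holomorphy in (b) follows from the decay just noted. The function $\eta^8q^{x-1/3}$ is multiplied by $e^{2\pi ix}$ under $T$. Expand $-4\sin^2(\pi x)=e^{2\pi ix}-2+e^{-2\pi ix}$. For $x>1$, this writes
\[
-4\sin^2(\pi x)\int_0^{i\infty}q^{x-1/3}\eta^8K\,d\tau
\]
as a sum of integrals over the vertical rays from $1$, $0$, $-1$, with kernels $K|T^{-1}$, $-2K$, $K|T$. The growth conditions allow us to move the outer rays so that they follow the unit circle to $i$ and then the imaginary axis. By \eqref{kernel}, the result is $\Lambda_K(q^{x-1/3})$.
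\end{proof}

\section{A Sum Rule for Central Charge at Most Eight}\label{sumrule}

Put $\varphi=E_4Y/\eta^{24}$ and define
\begin{equation}
K_+(\tau)=-\frac{\pi}{72}\,\tau^2\varphi(-1/\tau),\qquad
K_-=\frac{256}{3}\cdot\frac{(1-\lambda)(2+\lambda+2\lambda^2)}{\theta_3^4\,\lambda^2}.
\end{equation}
The second function is a multiple of the form $\psi_I$ of \cite{via}. The first differs from the even kernel used there, because we need a functional which does not vanish at $x=1$.

\begin{lem}
The functions $K_+$ and $K_-$ are kernels of signs $+1$ and $-1$.
\end{lem}
\begin{proof}
The function $K_+|S=-\pi\varphi/72$ is periodic, and it is $O(q)$ by \eqref{Y}. By \eqref{laws},
\[
\tau^2\varphi(-1/\tau)=\tau^2\varphi+\tau\varphi_1+\varphi_2,
\]
where $\varphi_1,\varphi_2$ are periodic and $O(q^{-1})$. The second difference of this expression is $2\varphi$, as required.

For $K_-$, the laws \eqref{laws} give
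\[
K_-|T^{\pm1}=\frac{256}{3}\cdot\frac{2-5\lambda+5\lambda^2}{\theta_3^4\,\lambda^2(1-\lambda)^2},\qquad
K_-|S=-\frac{256}{3}\cdot\frac{\lambda(5-5\lambda+2\lambda^2)}{\theta_3^4\,(1-\lambda)^2}.
\]
The identity
\[
2-5\lambda+5\lambda^2=(1-\lambda)^3(2+\lambda+2\lambda^2)+\lambda^3(5-5\lambda+2\lambda^2)
\]
shows that $K_-|S=K_--K_-|T$. Both equations \eqref{kernel} follow, because $K_-$ has period two. The growth conditions follow from $\lambda\sim16q^{1/2}$.
\end{proof}

Write $g_\pm=g_{K_\pm}$ and
\[
f(x,x')=g_+(x)g_-(x')+g_-(x)g_+(x').
\]

\begin{theorem}\label{main}
The function $f$ has the following properties.
\begin{itemize}
\item[(a)] Let $Z$ be a partition function with $0<c\leq8$, and put $a=(8-c)/24$. Then, with absolute convergence,
\[
\sum_{h,h'}d(h,h')\,f(h+a,h'+a)=0.
\]
\item[(b)] $f(x,x')=0$ if $x,x'$ are non-negative integers, or if $x=x'=1/3$.
\item[(c)] Let $x,x'>0$ be non-integers with $x-x'\in\Z$. Then $f(x,x')>0$, unless $x=x'\in[1/3,1)$.
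\end{itemize}
\end{theorem}

\noindent Before turning to the proof, we show that this implies the first result of the introduction.

\begin{proof}[Proof of Theorem \ref{A}]
If $0<c<8$, then $0<a<1/3$, and the vacuum term $f(a,a)$ is positive by (c). Some other term of the sum rule must be negative. By (b) and (c), it comes from a scalar with $1/3<h+a<1$. This is the asserted inequality for $\Delta=2h$.

Now let $c=8$, so that $a=0$, and assume that there is no relevant scalar. All terms of the sum rule are non-negative, so they all vanish. By (c), every state has $h,h'\in\Z$. Then $\eta(\tau)^8\eta(\tau')^8Z$ is a holomorphic modular form of weight four for ${\rm SL}(2,\Z)$ in each variable separately; for $S$ this is seen as follows. The function is invariant under $T$ in each variable and under $(S,S)$. Hence it is invariant in the first variable under $T$ and $STS^{-1}$, which generate the modular group, and likewise in the second. It is therefore a multiple of $E_4(\tau)E_4(\tau')$, and the multiple is $d(0,0)=1$.
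\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Two Laplace Transforms}

In this section modular forms are evaluated at $\tau=it$ unless indicated otherwise, so that $q=e^{-2\pi t}$ and $0<\lambda<1$. Define
\[
U(t)=q^{2/3}\eta^8K_+,\qquad V(t)=(1-\lambda^2)\prod_{n\geq1}(1+q^n)^{-16},
\]
and, for $x>1$,
\[
P(x)=\int_0^\infty U(t)e^{-2\pi(x-1)t}\,dt,\qquad Q(x)=\int_0^\infty V(t)e^{-2\pi(x-1)t}\,dt.
\]
By \eqref{ids},
\begin{equation}\label{H}
q^{-2/3}V=2^{16/3}\lambda^{-4/3}(1-\lambda)^{5/3}(1+\lambda).
\end{equation}
Differentiating and using \eqref{ids} again, we find
\[
\frac{d}{dt}\big(q^{-2/3}V\big)
=\frac{2\pi}{3}\,2^{16/3}\,\theta_3^4\,\lambda^{-4/3}(1-\lambda)^{5/3}(2+\lambda+2\lambda^2)
=2\pi\,\eta^8K_-.
\]
Since $V(t)\to0$ as $t\to0$, Proposition \ref{functional} and an integration by parts give
\begin{equation}\label{gpm}
g_+(x)=\sin^2(\pi x)\,P(x),\qquad g_-(x)=\sin^2(\pi x)\,(x-\tfrac13)\,Q(x).
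\end{equation}

\subsection{Estimates for the Kernels}

Put $t_0=7/(2\pi)=1.1140\ldots$ and $t_1=9/10$. We write $s_+=\max(s,0)$.

\begin{lem}\label{V}
For all $t>0$ one has $0<V(t)<1$ and $V(t)\geq1-e^{-2\pi(t-t_1)}$.
\end{lem}
\begin{proof}
Only the last inequality, for $t\geq t_1$, needs an argument. By \eqref{ids}, $\lambda^2\leq256q$. Also $\prod(1+q^n)^{-16}\geq1-16q/(1-q)\geq1-17q$. Hence $V\geq1-273q$, and $273<e^{2\pi t_1}$.
\end{proof}

\begin{lem}\label{U}
For all $t>0$ one has $U(t)>0$ and
\[
(t-t_0)_+\ \leq\ U(t)\ \leq\ (t-t_1)_++\tfrac14V(t).
\]
Moreover, $U(t)=t-t_0+O(te^{-2\pi t})$ as $t\to\infty$.
\end{lem}
\begin{proof}
We have $K_+(it)=\frac{\pi}{72}t^2\varphi(i/t)$, which is positive by \eqref{Y}. The transformation law of $E_2$ gives
\[
U=M\Big(\frac{\pi}{72}t^2Y+\frac t6(7E_2E_4-E_6)-t_0E_4\Big),\qquad M=E_4\prod_{n\geq1}(1-q^n)^{-16}.
\]
By \eqref{Y} and \eqref{Y1}, this reads $U=M(t-t_0+W)$, where $W=\sum_{n\geq1}b_n(t)q^n$ and
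\[
b_n(t)=(168\pi nt^2-504t)\big(\sigma_5(n)-n\sigma_3(n)\big)+(336nt-240t_0)\sigma_3(n).
\]
The asymptotic formula follows. For $t\geq1$ each $b_n(t)$ is non-negative, since $168\pi>504$ and $336>240t_0$. As $M\geq1$ and $t_0>1$, the lower bound follows.

For the upper bound we use the following estimates, valid for $t\geq1$, where $q<0.001868$:
\begin{equation}\label{num}
E_4<1.46,\qquad M<1.51,\qquad \frac{\pi}{72}Y<16700\,q^2.
\end{equation}
The first follows from $\sigma_3(n)<1.21\,n^3$ for $n\geq2$. The second then follows from $\prod(1-q^n)^{16}\geq1-16q/(1-q)>0.97$. For the third, \eqref{Y} and $\sigma_5(n)<1.04\,n^5$ give
\[
\frac{\pi}{72}Y\leq168\pi\Big(30q^2+1.04\sum_{n\geq3}n^6q^n\Big)<168\pi\cdot31.5\,q^2.
\]

Suppose that $t\geq1$. The coefficients of $q^n$ in \eqref{Y1} are negative for $n\geq2$: the value for $n=2$ is $-1512$, and $840\zeta(3)<504n$ for $n\geq3$. Therefore
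\[
W\leq(336t-267)q+16700\,t^2q^2<0.19,
\]
because the middle expression decreases on $t\geq1$ and is less than $0.188$ at $t=1$. The series $M-1$ has non-negative coefficients and no constant term, so $M-1\leq0.51e^{-2\pi(t-1)}$. Thus $(M-1)(t-t_0)\leq0.51/(2\pi e)<0.03$, and
\[
U\leq t-t_0+0.03+1.51\cdot0.19<t-t_1+0.11.
\]
By Lemma \ref{V}, $V/4\geq(1-e^{-\pi/5})/4>0.11$. This settles the case $t\geq1$.

Suppose that $t\leq1$, and let $u=1/t$. Formulas \eqref{laws}, \eqref{ids} and \eqref{H} give
\[
\frac{U(t)}{V(t)}=\frac{\pi}{72}\,u^2\,\frac{E_4Y}{\theta_2^{12}(\theta_3^4+\theta_4^4)}(iu).
\]
The $q$-expansions show that $\theta_2^{12}(iu)\geq2^{12}e^{-3\pi u}$ and $(\theta_3^4+\theta_4^4)(iu)\geq2$. By \eqref{num},
\[
\frac{U(t)}{V(t)}\leq\frac{1.46\cdot16700}{2^{13}}\,u^2e^{-\pi u}<3e^{-\pi}<\frac14. \qedhere
\]
\end{proof}

\subsection{Proof of (a) and (b)}

Apply $\Lambda_{K_+}$ to $Z$ in the variable $\tau$ and $\Lambda_{K_-}$ in the variable $\tau'$. Since $c\leq8$, Lemma \ref{growth} bounds the series of absolute values as in \eqref{class}, in both variables at once. The double integral therefore converges absolutely and can be computed term by term. By (P2) and Proposition \ref{functional}(a), it equals its own negative. Since $h-c/24=h+a-1/3$, we obtain
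\[
\sum d(h,h')\,g_+(h+a)\,g_-(h'+a)=0.
\]
Exchanging the two kernels and adding proves (a).

By Lemmas \ref{V} and \ref{U}, the formulas
\begin{align}
P(x)&=\frac{e^{-2\pi(x-1)t_0}}{4\pi^2(x-1)^2}+\int_0^\infty\big(U(t)-(t-t_0)_+\big)e^{-2\pi(x-1)t}\,dt,\label{Pc}\\
Q(x)&=\frac{1}{2\pi(x-1)}-\int_0^\infty\big(1-V(t)\big)e^{-2\pi(x-1)t}\,dt\label{Qc}
\end{align}
continue $P$ and $Q$ meromorphically to $\re x>0$, and \eqref{gpm} remains valid there. The only pole of $Q$ is a simple one at $x=1$. Lemma \ref{V} also gives $Q(x)=O(1/x)$ as $x\to0^+$. Hence $g_-$ vanishes at $x=1/3$ and at every non-negative integer. This proves (b).

\subsection{Proof of (c)}

By \eqref{Pc} and Lemma \ref{U}, $P(x)>0$ for all positive $x\neq1$. For these $x$, define
\[
r(x)=\Big(x-\frac13\Big)\frac{Q(x)}{2\pi P(x)}.
\]
If $x,x'$ are positive non-integers, then $g_+(x)$ and $g_+(x')$ are positive and
\begin{equation}\label{fr}
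f(x,x')=2\pi\,g_+(x)g_+(x')\big(r(x)+r(x')\big).
\end{equation}
The function $Q$ is positive on $(1,\infty)$ by its definition and negative on $(0,1)$ by \eqref{Qc}. So $r>0$ outside $[1/3,1]$. It remains to compare the negative values of $r$ with its values at least one unit further to the right.

\begin{claim}\label{c1}
If $1/3\leq x<1$, then $r(x)>-0.179$.
\end{claim}
\begin{proof}
Let $s=2\pi(1-x)$, and extend $V$ by zero to $t\leq0$. By \eqref{Qc} and Lemma \ref{V},
\[
-Q(x)=\int_{-\infty}^\infty\big(1-V(t)\big)e^{st}\,dt\leq e^{st_1}\Big(\frac1s+\frac1{2\pi-s}\Big)=\frac{e^{st_1}}{sx}.
\]
By \eqref{Pc}, $P(x)\geq e^{st_0}/s^2\geq e^{st_1}/s^2$. Hence
\[
-r(x)\leq\frac{(x-1/3)(1-x)}{x}=\frac43-x-\frac1{3x}\leq\frac43-\frac{2}{\sqrt3}<0.179. \qedhere
\]
\end{proof}

\begin{claim}\label{c2}
If $x\geq4/3$, then $r(x)>0.179$.
\end{claim}
\begin{proof}
Let $s=2\pi(x-1)$. Lemma \ref{V} gives
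\[
Q(x)\geq e^{-st_1}\Big(\frac1s-\frac1{s+2\pi}\Big)=\frac{e^{-st_1}}{sx}.
\]
By Lemma \ref{U}, $P(x)\leq e^{-st_1}/s^2+Q(x)/4\leq(x/s+1/4)\,Q(x)$. Therefore
\[
r(x)\geq\frac{x-1/3}{\frac{x}{x-1}+\frac\pi2}\geq\frac1{4+\pi/2}>0.179. \qedhere
\]
\end{proof}

Now take $x\leq x'$ as in (c). If $x\notin[1/3,1)$, then both $r(x)$ and $r(x')$ are positive. If $x\in[1/3,1)$ and $x'\neq x$, then $x'\geq4/3$, and the two claims give $r(x)+r(x')>0$. In view of \eqref{fr}, the proof of Theorem \ref{main} is complete.

\section{The Scalar Gap below Central Charge Twenty-Five}\label{25}

This section proves Theorem \ref{B}. It follows from \eqref{vir} that $n\leq d$, with equality when $h,h'<1$. A relevant scalar is thus a primary, and Theorem \ref{A} covers $1<c<8$. From now on $8\leq c<25$, that is, $7/24\leq\xi<1$. Put
\[
\delta=1-\xi=\frac{25-c}{24},\qquad \alpha=\sqrt{1+\xi},
\]
so that $2\xi<\alpha^2=2-\delta$. The constants $C,C_0,C_1,C_2$ and those implied by $O(\cdot)$ are absolute. The value of $C$ may change from line to line.

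We first show that a large scalar gap bounds the total weight of all primaries. We then show that, under this bound, the vacuum forces a scalar to appear.

\subsection{A Summation Formula}

Denote the function \eqref{vir} by $\Theta$. It satisfies
\begin{equation}\label{theta}
\Theta(\tau,\tau')=(-i\tau)^{-1/2}(-i\tau')^{-1/2}\,\Theta(-1/\tau,-1/\tau').
\end{equation}
Let $p_h=\sqrt{2(h-\xi)}$, taken in $[0,\infty)$ or in $i(0,\sqrt2)$, and let
\[
w(h)=e^{-2\pi\alpha\re p_h}.
\]
For a function $F(p,p')$, even in each variable, put $F[h,h']=F(p_h,p_{h'})$ when $h,h'>0$. When a weight is zero, evaluation at $p_0$ in that variable is replaced by evaluation at $p_0$ minus evaluation at $p_1$. Write
\[
\langle F\rangle=\sum n(h,h')F[h,h'].
\]
In this notation $\Theta=\langle e^{\pi i(\tau p^2+\tau'p'^2)}\rangle$, and \eqref{theta} says that $\langle F\rangle=\langle\widehat F\rangle$ for these Gaussians. The Fourier transform is taken with kernel $e^{-2\pi i(kp+k'p')}$.

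We note that
\begin{equation}\label{conv}
\sum n(h,h')w(h)w(h')<\infty.
\end{equation}
Indeed, for $t\leq1$ we have $\chi_h(it)\geq\frac t2e^{-2\pi ht}$. Hence \eqref{theta} gives, for $t,t'\leq1$ and a constant $C_Z$ depending on $Z$,
\[
\sum n(h,h')e^{-2\pi(ht+h't')}\leq C_Z\,(tt')^{-3/2}e^{2\pi\xi(1/t+1/t')}.
\]
Take $t=\sqrt{2\xi}/L$ and $t'=\sqrt{2\xi}/L'$ with $L,L'\geq2$. The primaries with $\re p_h\leq L$ and $\re p_{h'}\leq L'$ then have total multiplicity at most a constant times $(LL')^{3/2}e^{2\pi\sqrt{2\xi}(L+L')}$. This proves \eqref{conv}, because $\alpha>\sqrt{2\xi}$.

Let $R=C_0/\delta$, where $C_0$ will be chosen large, and set
\[
\psi(k)=\cosh(k/R)^{-2\pi\alpha R}.
\]
For real $k$,
\begin{equation}\label{psi}
e^{-2\pi\alpha|k|}\leq\psi(k)\leq2^{2\pi\alpha R}e^{-2\pi\alpha|k|}.
\end{equation}
So $\widehat\psi$ is holomorphic for $|\im p|<\alpha$, a strip which contains every $p_h$. With $\sinc x=\sin(\pi x)/(\pi x)$, our test function is
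\begin{align*}
G(p,p')&=\widehat\psi(p)\widehat\psi(p')\,e^{-\pi(p^2+p'^2)}\sinc\frac{p^2-p'^2}{2}\\
&=\widehat\psi(p)\widehat\psi(p')\int_{-1/2}^{1/2}e^{-\pi(1-iu)p^2-\pi(1+iu)p'^2}\,du.
\end{align*}
Let $\rho_u(s)=(1-iu)^{-1/2}e^{-\pi s^2/(1-iu)}$. Then $\widehat G$ is the entire function
\begin{equation}\label{Ghat}
\widehat G(p,p')=\int_{-1/2}^{1/2}(\rho_u*\psi)(p)\,(\rho_{-u}*\psi)(p')\,du.
\end{equation}

\begin{lem}\label{poisson}
$\langle G\rangle=\langle\widehat G\rangle$, and both sums converge absolutely.
\end{lem}
\begin{proof}
Consider first
\[
F=\cos(2\pi kp)\cos(2\pi k'p')\,e^{-\pi(1-iu)p^2-\pi(1+iu)p'^2}.
\]
Its transform is the average of the four products $\rho_u(p\pm k)\rho_{-u}(p'\pm k')$. Both $\langle F\rangle$ and $\langle\widehat F\rangle$ are entire in $(k,k')$. Their Taylor coefficients at the origin agree, as one sees by differentiating \eqref{theta} at $(\tau,\tau')=(u+i,-u+i)$. So $\langle F\rangle=\langle\widehat F\rangle$.

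Now integrate against $\psi(k)\psi(k')\,dk\,dk'\,du$. On the left, Fubini's theorem applies by \eqref{psi}, since $|\cos(2\pi kp_h)|\leq e^{2\pi\sqrt{2\xi}|k|}$. On the right, $\int|\rho_u(p_h\pm k)|\psi(k)\,dk$ is at most $w(h)$ times a constant depending on $R$, and \eqref{conv} applies.
\end{proof}

\subsection{Positivity of the Fourier Transform}

\begin{lem}\label{pos}
If $C_0$ is large enough, then for all $(h,h')\neq(0,0)$ with $h,h'\geq0$ and $h-h'\in\Z$,
\[
\widehat G[h,h']\geq\frac{\delta}{R}\,w(h)w(h').
\]
Moreover, $\widehat G[0,0]=O(1)$.
\end{lem}
\begin{proof}
For complex $|z|\leq1$ and real $|u|\leq1/2$, define
\[
A_u(z)=\int_{\R}\rho_u(s)\big(\cosh(s/R)+z\sinh(s/R)\big)^{-2\pi\alpha R}\,ds.
\]
The base of the power has real part at least $e^{-|s|/R}$. We use the principal branch, and the power has modulus at most $e^{2\pi\alpha|s|}$. So $A_u$ is even, bounded, and holomorphic in the open disc. The addition formula for $\cosh$ gives
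\[
(\rho_u*\psi)(p_h)=\psi(p_h)A_u(z_h),\qquad z_h=\tanh(p_h/R).
\]
Uniformly in $|z|\leq1$ and $s\in\R$,
\[
\big(\cosh(s/R)+z\sinh(s/R)\big)^{-2\pi\alpha R}=e^{-2\pi\alpha zs}+O\big(R^{-1}s^2e^{2\pi\alpha|s|}\big).
\]
For $s^2\leq R$ this follows from Taylor's formula for the logarithm of the base. For $s^2>R$ it follows from the bound on the modulus. Hence $A_u(z)=e^{\pi(1-iu)\alpha^2z^2}+O(1/R)$. By \eqref{Ghat},
\[
\widehat G(p_h,p_{h'})=\psi(p_h)\psi(p_{h'})B(z_h,z_{h'}),
\]
where, on the closed unit bidisc,
\begin{align*}
B(z,z')&=\int_{-1/2}^{1/2}A_u(z)A_{-u}(z')\,du\\
&=e^{\pi\alpha^2(z^2+z'^2)}\sinc\frac{\alpha^2(z^2-z'^2)}{2}+O(1/R).
\end{align*}
The symmetry $u\mapsto-u$ and evenness show that $B$ is real when $z^2$ and $z'^2$ are real.

For $z,z'\in[0,1]$, the argument of $\sinc$ has absolute value at most $\alpha^2/2=1-\delta/2$. This is where $c<25$ is essential. Since $\sinc x\geq1-|x|$ on $[-1,1]$, the main term is at least $\delta/2$. Each $z_h$ either lies in $[0,1)$, or is imaginary and $O(1/R)$. As $1/R=\delta/C_0$, we conclude that $B(z_h,z_{h'})\geq\delta/4$ for all $h,h'\geq0$, once $C_0$ is large. Also $\psi(p_h)\geq w(h)$: for real $p_h$ this is \eqref{psi}, and for imaginary $p_h$ we have $\psi(p_h)\geq1$. This proves the lemma when $h,h'>0$.

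Let $h>0$ and $h'=0$; the opposite case is symmetric. Since $B$ is even and bounded in its second variable, Cauchy's estimate gives $B(z_h,z_j)=B(z_h,0)+O(R^{-2})$ for $j=0,1$. Further, $\psi(p_j)=1-\pi\alpha p_j^2/R+O(R^{-2})$ and $p_1^2-p_0^2=2$. Therefore
\[
\widehat G[h,0]=\psi(p_h)\Big(\frac{2\pi\alpha}{R}B(z_h,0)+O(R^{-2})\Big).
\]
The bracket is at least $(\pi/2-C/C_0)\,\delta/R\geq\delta/R$, and $w(0)=1$. The same expansions show that $\widehat G[0,0]$ is bounded.
\end{proof}

A prime on a sum will indicate that the vacuum is omitted.

\begin{prop}\label{mass}
Suppose that every non-vacuum scalar primary has dimension at least $2+R^2$. Then
\[
{\sum}'\,n(h,h')w(h)w(h')\leq e^{C_1R}.
\]
\end{prop}
\begin{proof}
Because of the factor $\sinc(h-h')$, we have $G[h,h']=0$ for every non-scalar pair other than $(1,0)$ and $(0,1)$. For these two, the value is $-G(p_1,p_1)\leq0$.

A non-vacuum scalar primary has real $p_h\geq R$. Since $|\widehat\psi|\leq\int\psi\leq\pi R$ on the real line and $\delta\geq1/R$, we obtain, for large $C_0$,
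\[
G[h,h]\leq\pi^2R^2e^{-2\pi p_h^2}\leq\frac{\delta}{2R}\,w(h)^2.
\]
For the vacuum, \eqref{psi} and $\alpha-\sqrt{2\xi}\geq\delta/3$ give $|\widehat\psi(p_j)|\leq2^{2\pi\alpha R}/\delta$ for $j=0,1$. Hence $|G[0,0]|\leq e^{CR}$. Lemmas \ref{poisson} and \ref{pos} now yield
\[
0=\langle\widehat G-G\rangle\geq\frac{\delta}{2R}\,{\sum}'\,n(h,h')w(h)w(h')-e^{CR},
\]
and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

Fix $C_0$ as above. Let $t=1/(C_2R)\leq1/4$, where $C_2\geq1$ will be chosen large. Suppose that every non-vacuum scalar primary has dimension at least $2+9/t^2$. Then Proposition \ref{mass} applies. We estimate
\[
I=\int_{-1/2}^{1/2}\Theta(u+it,-u+it)\,du
\]
in two ways.

The integral selects the monomials of spin zero in $\Theta$. The vacuum contributes $O(1)$, and the primaries $(1,0)$ and $(0,1)$ contribute non-positive terms. Every other contribution comes from a scalar primary with $p_h\geq3/t\geq2\alpha/t$, for which $e^{-2\pi tp_h^2}\leq w(h)^2$. Thus
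\begin{equation}\label{up}
I\leq C+e^{C_1R}.
\end{equation}

Next apply \eqref{theta} with $\tau=u+it$ and $\tau'=-\bar\tau$. The prefactor $1/|\tau|$ lies between $1$ and $1/t$. Both transformed arguments have imaginary part $v=t/|\tau|^2\in[3t,1/t]$. The vacuum term $|\chi_0(-1/\tau)|^2$ is non-negative. For $|u|\leq t^2$ we have $v\geq1/t-t$, so the vacuum contributes at least $C^{-1}t^2e^{4\pi\xi/t}$ to $I$.

For the other terms we use
\[
|\chi_h(-1/\tau)|\leq2e^{-\pi vp_h^2}\leq
\begin{cases}
2w(h)\,e^{\pi\alpha^2/v}, & h\geq\xi,\\
2w(h)\,e^{2\pi\xi v}, & h<\xi.
\end{cases}
\]
Every non-vacuum primary has $\max(h,h')\geq1>\xi$, so the second case occurs for at most one of its weights. The resulting exponent is $2\pi\alpha^2/v$ or $\pi\alpha^2/v+2\pi\xi v$. Both are convex in $v$. Since $\xi\geq7/24$ implies $2\alpha^2/3\leq3\xi$, evaluation at $v=3t$ and $v=1/t$ bounds both by $3\pi\xi/t+O(1)$. Proposition \ref{mass} gives
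\begin{equation}\label{low}
I\geq C^{-1}t^2e^{4\pi\xi/t}-Ct^{-1}e^{C_1R+3\pi\xi/t}.
\end{equation}

Together, \eqref{up} and \eqref{low} imply $t^3e^{7\pi/(24t)}\leq Ce^{C_1R}$. Since $1/t=C_2R$ and $R\geq1$, this is false for a sufficiently large absolute constant $C_2$. Hence some non-vacuum scalar primary has dimension less than $2+9C_0^2C_2^2\,\delta^{-2}$. This proves Theorem \ref{B}.

\section{A Consequence for Narain Lattices}\label{narain}

A {\bf Narain lattice} of signature $(m,m)$ is a lattice $L\subset\R^m\oplus\R^m$ which is even and unimodular for the form $|p|^2-|p'|^2$ \cite{nar}. Let $\mu(L)$ be the least value of $|p|^2+|p'|^2$ on the non-zero isotropic vectors of $L$. Upper bounds for this quantity were obtained by Benjamin and Chang \cite{bc}. For the related problem in which all non-zero vectors are admitted, see \cite{acht,cj}.

\begin{cor}
Every Narain lattice of signature $(8,8)$ satisfies $\mu(L)\leq4$. Equality holds exactly when $L$ is the direct sum of a copy of $E_8$ in each of the two factors $\R^8$.
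\end{cor}
\begin{proof}
By Poisson summation,
\[
Z_L=\eta(\tau)^{-8}\eta(\tau')^{-8}\sum_{(p,p')\in L}q^{|p|^2/2}q'^{\,|p'|^2/2}
\]
is a partition function of central charge eight. Its relevant scalars come precisely from the non-zero isotropic vectors with $|p|^2+|p'|^2<4$. If $\mu(L)\geq4$, then Theorem \ref{A}(b) shows that the sum over $L$ equals $E_4(\tau)E_4(\tau')$. The intersection of $L$ with either factor is then an even lattice with theta series $E_4$, hence a copy of $E_8$. The sum of the two copies is unimodular, so it is all of $L$. For this lattice $\mu(L)=4$.
\end{proof}

Each primitive isotropic vector determines a cusp of the Narain moduli space, and the inequality $|p|^2+|p'|^2<4$ defines a neighborhood of that cusp. The corollary says that, in signature $(8,8)$, these explicit neighborhoods cover the moduli space with exactly one point left out.

Finally, when $Z$ comes from a unitary conformal field theory, Theorem \ref{A}(b) identifies the theory as well as its spectrum. Since $d(1,0)=248$, the holomorphic currents form a reductive Lie algebra of dimension $248$. Its rank is at most its Sugawara central charge, which is at most $c=8$ \cite{go}. The only reductive Lie algebra of dimension $248$ and rank at most eight is $E_8$, and $248k/(k+30)\leq8$ forces the level $k$ to be one. The same holds for the antiholomorphic currents. The product of the two vacuum modules already has character $Z_{E_8}$, so it is the whole space of states. The $E_8$ model at level one is therefore the only theory with $0<c\leq8$ which has no relevant scalar.

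\end{document}
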